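\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Thintro}{Theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\title[Lyapunov exponents in arithmetic groups]{A uniform comparison between the Lyapunov exponent and the joint spectral radius in arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a probability measure on an irreducible arithmetic lattice of a semisimple Lie group $G$, for instance on any irreducible lattice of higher rank. Suppose that $\mu$ gives mass at least $p$ to each point of a set $S$ generating a Zariski dense subgroup. We prove that the top Lyapunov exponent of $\mu$ is at least $cp^C\log R(S)$, where $R(S)$ is the joint spectral radius and $c,C$ depend only on $\dim G$.

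It follows that, for fixed $G$ and $k$, the Furstenberg measure of the uniform walk on such a set of $k$ elements is singular, with at most finitely many exceptions up to conjugacy, all lattices taken together.

Both results come from a lower bound for the sum of the Lyapunov exponents over the places of a number field. We build a family of words of bounded length which is Schottky at enough places, and we run a pivoting argument at each of them.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and statement of the results}

Let $G$ be a non-trivial connected semisimple Lie group with trivial centre and no compact factor. We view it as a subgroup of $\SL(\mathfrak g)$ through the adjoint representation. Given a probability measure $\mu$ on $G$, let $X_n=\gamma_1\cdots\gamma_n$ be a product of independent matrices of law $\mu$. The top Lyapunov exponent of $\mu$ and the joint spectral radius of a finite set $S\subset G$ are
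\[
\lambda(\mu):=\lim_n\frac1n\EE\log\|X_n\|\in[0,+\infty],
\qquad
R(S):=\lim_n\max_{g\in S^n}\|g\|^{1/n}.
\]
If $\mu$ is supported on $S$, then $\lambda(\mu)\le\log R(S)$. Furstenberg's theorem \cite{Fu} gives $\lambda(\mu)>0$ when the support generates a Zariski dense subgroup, but it gives no estimate.

Does a typical product always achieve a definite fraction of the maximal growth rate? Fujiwara and Tanaka \cite{FT} recently obtained uniform bounds of this kind for groups acting on Gromov hyperbolic spaces and for discrete groups in pinched negative curvature. Our first result answers the question in every rank for subgroups of arithmetic lattices. By Margulis' theorem \cite{Ma}, all irreducible lattices are arithmetic when $G$ has real rank at least two.

\begin{Thintro}[Uniform lower bound for the Lyapunov exponent]\label{th:lattice}
There are constants $c,C>0$, depending only on $\dim G$, with the following property. Let $\Gamma<G$ be an irreducible arithmetic lattice with field of definition $K$. Let $S\subset\Gamma$ be a finite set generating a Zariski dense subgroup of $G$. Let $\mu$ be a probability measure on $\Gamma$ with $\mu(s)\ge p$ for all $s\in S$. Then
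\[
\lambda(\mu)\ge c\,p^{C}\bigl(\log R(S)+[K:\QQ]\bigr).
\]
\end{Thintro}

The measure need not be symmetric, and nothing is assumed about it outside $S$. For the uniform measure on a set $S$ of $k$ elements, the theorem shows that $\lambda(\mu)$ and $\log R(S)$ agree up to a factor which is polynomial in $k$ and independent of the lattice.

Our second result concerns the Furstenberg measure, that is, the $\mu$-stationary probability measure on the flag variety of $G$. The singularity conjecture of Kaimanovich and Le Prince \cite{KL}, in its form for discrete groups, predicts that this measure is singular with respect to Lebesgue measure when $\mu$ is finitely supported.

\begin{Thintro}[Finiteness and singularity]\label{th:finite}
Fix $G$ and $0<p<1$. Let $\mathcal M$ be the set of finitely supported probability measures on $G$ whose atoms all have mass at least $p$, and whose support generates a Zariski dense subgroup of some irreducible arithmetic lattice.
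\begin{enumerate}
\item For every $B$, the supports of the measures $\mu\in\mathcal M$ with $\lambda(\mu)\le B$ form finitely many conjugacy classes.
\item The supports of the measures $\mu\in\mathcal M$ whose Furstenberg measure is not singular form finitely many conjugacy classes.
\end{enumerate}
\end{Thintro}

Two things are not settled here. We do not decide whether the exceptions in (2) occur. We also do not know whether the bound $\lambda(\mu)\ge cp^C\log R(S)$ holds for all discrete Zariski dense subgroups of a simple group of higher rank.

Paragraph \ref{intro:toy} shows why some arithmetic hypothesis is needed. In Paragraph \ref{intro:height} we state the main technical result, Theorem \ref{th:height}, and in Paragraph \ref{intro:lattice} we deduce the two theorems above from it. Sections \ref{sec:cones} to \ref{sec:end} prove Theorem \ref{th:height}.

\subsection{The diagonal toy model}\label{intro:toy}

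Let $a=\operatorname{diag}(e^L,e^{-L})$ with $L$ large. The uniform measure on $\{a^{\pm1}\}$ has exponent $0$, while $\log R=L$. The exponent is an infimum of continuous functions of the matrices, so it is upper semicontinuous. For a generic $b$ close enough to $a$, the set $\{a^{\pm1},b^{\pm1}\}$ therefore generates a Zariski dense subgroup of $\SL_2(\RR)$ and has exponent at most $1$.

Pairing $a$ and $b$ with the generators of a fixed Schottky group gives discrete Zariski dense subgroups of $\SL_2(\RR)\times\SL_2(\RR)$ with bounded exponent and unbounded joint spectral radius. So Zariski density and discreteness do not suffice for a general semisimple $G$.

In these examples the determinants which certify Zariski density are much smaller than any fixed power of $e^{-L}$. Over a number field, the product formula limits how often this can happen.

\subsection{Notion of height}\label{intro:height}

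Let $K$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual or the $\ell$-adic absolute value of $\QQ$, and let $n_v=[K_v:\QQ_v]/[K:\QQ]$. The Weil height is $h(z)=\sum_vn_v\log^+|z|_v$. For $z\neq0$ it satisfies
\[
h(zz')\le h(z)+h(z'),\qquad h(z+z')\le h(z)+h(z')+\log2,
\]
\[
h(1/z)=h(z),\qquad \sum_vn_v\bigl|\log|z|_v\bigr|=2h(z).
\]

We use the supremum norm on $K_v^d$ and the associated operator norms. We write $\rho_v$, $R_v$ and $\lambda_v$ for the spectral radius, the joint spectral radius and the top exponent at $v$. Note that $\|g\|_v\ge\rho_v(g)\ge1$ when $\det g=1$. For an element $g$, a finite subset $S$ and a probability measure $\mu$ of $\SL_d(K)$, put
\[
h(g):=\sum_vn_v\log\rho_v(g),\qquad
\hat h(S):=\sum_vn_v\log R_v(S),\qquad
\hat\lambda(\mu):=\sum_vn_v\lambda_v(\mu).
\]
These numbers do not change when $K$ is enlarged. The second is Breuillard's normalized height \cite{Br}. It satisfies $\hat h(S^m)=m\hat h(S)$, and $h(g)\le m\hat h(S)$ for $g\in S^m$. The eigenvalues of $g$ have Weil height at most $h(g)$.

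\begin{Th}[Lower bound for the sum of the exponents]\label{th:height}
For every $d$ there are $c,C>0$ with the following property. Let $K$ be a number field. Let $S\subset\SL_d(K)$ be a finite set generating a group whose Zariski closure $\GG$ is connected, semisimple and non-trivial. Let $\mu$ be a probability measure on $\GG(K)$ with $\mu(s)\ge p$ for all $s\in S$. Then
\[
\hat\lambda(\mu)\ge c\,p^C\bigl(\hat h(S)+1\bigr).
\]
\end{Th}

For a measure on $\SL_d(\ZZ)$ only the real place contributes, and the conclusion reads $\lambda(\mu)\ge cp^C(\log R(S)+1)$.

\subsection{Consequences for lattices}\label{intro:lattice}

We use the standard description of an irreducible arithmetic lattice $\Gamma<G$, see \cite[Chapter IX]{Ma} and \cite[\S1]{BP}. There are a number field $K$, called the field of definition, an absolutely simple adjoint $K$-group $\GG$, and a set $V$ of Archimedean places, such that:
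\begin{itemize}
\item $G=\prod_{v\in V}\GG(K_v)^\circ$;
\item $\GG(K_v)$ is compact at the other Archimedean places;
\item $\Gamma$ is a subgroup of $\GG(K)$ commensurable with $\GG(\mathcal O_K)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
Let $\GG$ act on its Lie algebra, whose dimension is at most $\dim G$. The set $S$ generates a Zariski dense subgroup of $\GG$. At each place $v\notin V$ the group $\Gamma$ is bounded, so $\lambda_v(\mu)=\log R_v(S)=0$. Moreover $\lambda(\mu)\ge\lambda_v(\mu)$ for $v\in V$, $R(S)=\max_{v\in V}R_v(S)$ and $|V|\le\dim G$. Hence
\[
[K:\QQ]\,\hat\lambda(\mu)\le2\dim(G)\,\lambda(\mu)
\quad\text{and}\quad
[K:\QQ]\,\hat h(S)\ge\log R(S).
\]
It remains to multiply the inequality of Theorem \ref{th:height} by $[K:\QQ]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
(1) Let $S$ be the support of $\mu$. Since $|S|\le1/p$, we may fix its cardinality and order it as a tuple. If $\lambda(\mu)\le B$, Theorem \ref{th:lattice} bounds both $[K:\QQ]$ and $\log R(S)$. It therefore bounds $\hat h(S)\le\log R(S)$.

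Fix a positive word $w$. The trace of $w(S)$ on the Lie algebra of $\GG$ has bounded degree and bounded height. By Northcott's theorem it takes finitely many values. The trace of $w(S)$ on $\mathfrak g$ is a sum of boundedly many conjugates of this number, so it also takes finitely many values.

A completely reducible tuple of matrices is determined up to conjugacy by the traces of a fixed finite list of words \cite{Pr}. Our tuples thus form finitely many $\GL(\mathfrak g)$-conjugacy classes. A matrix conjugating one Zariski dense tuple of $G$ to another normalizes $G$, and so induces an automorphism of $G$. As $\operatorname{Out}(G)$ is finite, (1) follows.

(2) By (1), it is enough to show that the Furstenberg measure $\xi$ is singular when $\lambda(\mu)>\log|S|$. Let $\operatorname{Jac}(g,x)$ be the Jacobian of $g$ at a flag $x$. We use the law of large numbers for the Iwasawa cocycle \cite[Chapter 10]{BQ}. It says that for every $x$, the variable $-\frac1n\log\operatorname{Jac}(X_n,x)$ converges in probability to the sum of the positive roots, with multiplicity, evaluated at the Lyapunov vector. This sum is at least $\lambda(\mu)$, which is its largest term.

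Choose $L$ with $\log|S|<L<\lambda(\mu)$. For $g\in S^n$ put $A_g=\{x:\operatorname{Jac}(g,x)\le e^{-Ln}\}$, and let $Z_n=\bigcup_{g\in S^n}gA_g$. The Lebesgue measure of $Z_n$ is at most $|S|^ne^{-Ln}$, which tends to $0$. By stationarity,
\[
\xi(Z_n)\ge\sum_g\mu^{*n}(g)\,\xi(A_g)\longrightarrow1.
\]
So the two measures are mutually singular.
\end{proof}

\subsection{Background}

Uniform statements about finitely generated linear groups go back to Eskin, Mozes and Oh \cite{EMO} and to Breuillard and Gelander \cite{BG}. Breuillard \cite{Br} introduced the normalized height and proved that it has a gap. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} turned this gap into a Margulis lemma whose constant is linear in $[K:\QQ]$, and the term $[K:\QQ]$ in Theorem \ref{th:lattice} has the same origin. Breuillard and Fujiwara \cite{BF} compared the joint spectral radius with the joint minimal displacement in non-positive curvature. These works produce words with large growth, whereas we have to control typical words.

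Kaimanovich and Le Prince \cite{KL} constructed singular Furstenberg measures by making the exponents large while keeping the entropy bounded. The proof of Theorem \ref{th:finite}(2) uses the same mechanism, and the new point is that it applies outside finitely many conjugacy classes. Without discreteness, finitely supported measures can have absolutely continuous stationary measures \cite{Bo}. For singularity in families of cocompact Fuchsian groups, see \cite{KT}.

\subsection{About the method}

Placing a proximal element in many general positions is the idea of Abels, Margulis and Soifer \cite{AMS}. Doing so with words of bounded length, and controlling transversality arithmetically, follows \cite{EMO,BG,Br}.

To prevent the rest of the walk from cancelling these words, we use Gou\"ezel's pivotal times \cite{Go}. P\'eneau \cite{Pe} adapted them to products of matrices over local fields, and Proposition \ref{prop:local} is a variant of his lower bound for contracting measures. We need a form that loses no numerical factor at the ultrametric places, where the available gap can be arbitrarily small. We prove it directly, using a transitive relation between cones.

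\section{Local-to-global property for linked cones}\label{sec:cones}

In this section and in Section \ref{sec:pivot}, $\KK$ is a completion of a number field and $\KK^D$ carries the supremum norm. For $0<\delta\le1$, put $\delta_0=\delta/2$ if $\KK$ is Archimedean and $\delta_0=\delta$ otherwise. For a vector $u$ and a linear form $f$, we write $uf$ for the map $z\mapsto f(z)u$.

\begin{Def}[Schottky family]\label{def:schottky}
A family $(s_{ij})_{1\le i,j\le M}$ in $\SL_D(\KK)$ is Schottky of strength $\Theta\ge1$ if there are $0<\delta\le1$, vectors $u_i$ of norm $1$ and linear forms $f_j$ of norm $1$ such that:
\begin{enumerate}
\item for every linear form $\varphi$, at most $M/20$ indices $i$ satisfy $|\varphi(u_i)|<\delta\|\varphi\|$;
\item for every vector $z$, at most $M/20$ indices $j$ satisfy $|f_j(z)|<\delta\|z\|$;
\item $s_{ij}=\beta_{ij}(u_if_j+r_{ij})$, where $\|r_{ij}\|<\delta_0^3$ and the scalar $\beta_{ij}$ satisfies $|\beta_{ij}|\delta_0^2\ge\Theta$.
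\end{enumerate}
\end{Def}

Fix such a family. For any matrix $g$, some coordinate form $\varphi$ has $\|\varphi g\|=\|g\|$. So (1) implies
\begin{equation}\label{eq:left}
\#\{i:\|gu_i\|<\delta\|g\|\}\le M/20.
\end{equation}

\begin{Def}[Links]
Let $\mathcal C_j=\{z:|f_j(z)|\ge\delta_0\|z\|\}$. A matrix $Y$ links $j$ to $j'$ if $Y\mathcal C_j\subset\mathcal C_{j'}$ and $\|Yz\|\ge\Theta\|z\|$ for all $z\in\mathcal C_j$.
\end{Def}

If $Y$ links $j$ to $j'$ and $Y'$ links $j'$ to $j''$, then $Y'Y$ links $j$ to $j''$. Since $\mathcal C_j\ne\{0\}$, a product of $r$ successive links has norm at least $\Theta^r$.

\begin{Lem}[Creation of a link]\label{lem:link}
Let $g\in\SL_D(\KK)$ and let $i,j'$ satisfy
\begin{equation}\label{eq:test}
\|gu_i\|\ge\delta\|g\|\quad\text{and}\quad|f_{j'}(gu_i)|\ge\delta\|gu_i\|.
\end{equation}
Then $gs_{ij}$ links $j$ to $j'$, for every $j$.
\end{Lem}

\begin{proof}
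Let $z\in\mathcal C_j\setminus\{0\}$. Write $gs_{ij}z=\beta_{ij}(y+e)$ with $y=f_j(z)gu_i$ and $e=gr_{ij}z$. Then
\[
\|y\|\ge\delta\delta_0\|g\|\|z\|,\qquad
|f_{j'}(y)|\ge\delta\|y\|,\qquad
\|e\|<\frac{\delta_0^2}{\delta}\|y\|.
\]
In the ultrametric case $\|e\|<\delta\|y\|$, so $\|y+e\|=\|y\|$ and $|f_{j'}(y+e)|=|f_{j'}(y)|$. In the Archimedean case $\|e\|<\frac\delta4\|y\|$, so
\[
\tfrac34\|y\|\le\|y+e\|\le\tfrac54\|y\|
\quad\text{and}\quad
|f_{j'}(y+e)|\ge\tfrac{3\delta}4\|y\|.
\]
In both cases $y+e\in\mathcal C_{j'}$ and $\|y+e\|\ge\delta_0^2\|g\|\|z\|$. We conclude because $\|g\|\ge1$.
\end{proof}

\section{Construction of a Schottky family of small height}\label{sec:schottky}

Throughout this section $S$ and $\GG$ are as in Theorem \ref{th:height}, and $1\in S$. The word \emph{bounded} means bounded in terms of $d$ alone. The letter $C$ denotes a bounded constant which may change from line to line. We enlarge $K$ whenever this is convenient.

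\begin{Prop}[One family for many places]\label{prop:schottky}
There is a bounded integer $m$ such that, after a finite extension of $K$, one can find:
\begin{itemize}
\item a representation $\pi:\GG\to\SL_D$ over $K$, isomorphic to a subrepresentation of an exterior power of $K^d$;
\item elements $g_{ij}\in S^m$, for $1\le i,j\le M$;
\item a set of places $\mathcal P$ and positive numbers $(t_v)_{v\in\mathcal P}$,
\end{itemize}
such that $(\pi(g_{ij}))$ is Schottky of strength $e^{t_v}$ over $K_v$ for every $v\in\mathcal P$, and
\[
\sum_{v\in\mathcal P}n_vt_v\ge C^{-1}|S|^{-C}\bigl(\hat h(S)+1\bigr).
\]
\end{Prop}

We use three known results. In the first two, $F\subset\SL_d(K)$ is a finite set containing $1$.

\begin{itemize}
\item[(A)] \emph{Bochi's inequality} (\cite{Boc}, and \cite[\S2]{Br} for all local fields). There are bounded $k_1,C_1$ such that, at every place $v$,
\[
\log R_v(F)\le\max_{g\in F^{k_1}}\log\rho_v(g)+C_1\mathbf 1_{v\mid\infty}.
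\]
\item[(B)] \emph{Breuillard's height gap theorem} \cite{Br}. There is $\varepsilon_0=\varepsilon_0(d)>0$ such that $\hat h(F)\ge\varepsilon_0$ unless $F$ generates a virtually solvable group.
\item[(C)] \emph{The theorems of Mal'cev and Platonov} \cite[Chapters 3 and 10]{We}. A virtually solvable subgroup of $\GL_d(\overline\QQ)$ has a triangularizable subgroup of bounded index.
\end{itemize}

Bounding the maximum in (A) by a sum and summing over the places gives
\begin{equation}\label{eq:bochi}
\hat h(F)\le|F|^{k_1}\max_{g\in F^{k_1}}h(g)+C_1.
\end{equation}

\subsection{A short word of large height}

\begin{Lem}[Escape]\label{lem:escape}
For every $r$ there is $m=m(d,r)$ such that a polynomial of degree at most $r$ in the matrix entries which vanishes on $S^m$ vanishes on $\GG$.
\end{Lem}

\begin{proof}
Let $I_m$ be the space of such polynomials over $\overline\QQ$ that vanish on $S^m$. These spaces decrease, so $I_m=I_{m+1}$ for some $m\le\dim I_0$. Then $I_m$ is stable under $P\mapsto P(s\,\cdot)$ for $s\in S$. Its elements therefore vanish on the semigroup generated by $S$. The Zariski closure of a semigroup of invertible matrices is a group, and here it is $\GG$.
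\end{proof}

\begin{Lem}\label{lem:large}
There are a bounded integer $k_0$ and an element $a\in S^{k_0}$ such that $H:=h(a)$ satisfies
\[
\hat h(S')+1\le C|S'|^{k_1}H\qquad\text{whenever }1\in S'\subset S.
\]
\end{Lem}

\begin{proof}
By (C) there is a bounded integer $e\ge1$ such that the identity $\tr(x^ey^ex^{-e}y^{-e})=d$ holds in every virtually solvable subgroup of $\SL_d(\overline\QQ)$.

This identity fails in $\GG$. Indeed, there is a non-trivial morphism $\SL_2\to\GG$. For the two elementary unipotent matrices of $\SL_2(\ZZ)$, the commutator above has trace $2+e^4$, hence positive eigenvalues different from $1$. Its trace in a non-trivial representation of dimension $d$ is larger than $d$.

Applying Lemma \ref{lem:escape} to each variable in turn, we find words $x,y$ of bounded length in $S$ for which the identity fails. Let $F=\{1,x,y\}$, and choose a bounded integer $r$ with $r\varepsilon_0\ge C_1+1$. By (B) we have $\hat h(F^r)\ge C_1+1$. By \eqref{eq:bochi}, some $g\in F^{rk_1}$ has $h(g)\ge3^{-rk_1}$.

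Take a bounded $k_0\ge k_1$ with $F^{rk_1}\subset S^{k_0}$, and let $a$ maximize $h$ on $S^{k_0}$. Then $H\ge3^{-rk_1}$, and the lemma follows from \eqref{eq:bochi} applied to $S'$.
\end{proof}

We fix $a$ and $H$ for the rest of the section. Note that $H\ge1/C$.

\subsection{Choice of the representation}

Let $\theta_1,\dots,\theta_d\in K$ be the eigenvalues of $a$. For a non-empty proper subset $J\subset\{1,\dots,d\}$, put
\[
t_v(J)=\log^+\frac{\min_{i\in J}|\theta_i|_v}{\max_{i\notin J}|\theta_i|_v}.
\]
Order the eigenvalues by their absolute value at $v$. The smallest has absolute value at most $1$, so summing the consecutive gaps gives $\log\rho_v(a)\le\sum_Jt_v(J)$. We can thus fix $J$ such that $t_v:=t_v(J)$ satisfies
\begin{equation}\label{eq:gap}
\sum_vn_vt_v\ge2^{-d}H.
\end{equation}

Write $\wedge$ for the exterior power of degree $|J|$, and let $\theta=\prod_{i\in J}\theta_i$. At a place with $t_v>0$, all other eigenvalues of $\wedge a$, counted with multiplicity, have absolute value at most $e^{-t_v}|\theta|_v$. Such a place exists. Hence $\theta$ is a simple eigenvalue, and $\theta\ne1$ because $\det(\wedge a)=1$.

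Decompose $\wedge K^d$ into absolutely irreducible $\GG$-modules. Let $(W,\pi)$ be the summand in which $\theta$ occurs, and let $D=\dim W\le2^d$. Since $\GG$ is connected and semisimple, $\det\pi=1$. Thus $D\ge2$, and $1\le|\theta|_v^De^{-(D-1)t_v}$ when $t_v>0$. This gives
\begin{equation}\label{eq:theta}
\log|\theta|_v\ge t_v/2\qquad\text{when }t_v>0.
\end{equation}
Let $u\in W$ and $f\in W^*$ be right and left eigenvectors of $\pi(a)$ for $\theta$, with $f(u)=1$. Put $M=20D$.

\begin{Lem}[General position]\label{lem:position}
There are words $x_1=1,x_2,\dots,x_M$ and $y_1=1,y_2,\dots,y_M$ of bounded length in $S$ such that any $D$ of the vectors $u_i:=\pi(x_i)u$ are independent, and so are any $D$ of the forms $f_j:=f\circ\pi(y_j)$.
\end{Lem}

\begin{proof}
Suppose that $x_1,\dots,x_i$ have been chosen. For each $I\subset\{1,\dots,i\}$ with $|I|<D$, choose a non-zero form $\varphi_I$ on $W$ vanishing on $(u_l)_{l\in I}$. Each function $g\mapsto\varphi_I(\pi(g)u)$ is non-zero on $\GG$, because $\pi$ is irreducible. Their product is non-zero because $\GG$ is connected. It is the restriction of a polynomial of bounded degree, so Lemma \ref{lem:escape} provides $x_{i+1}$. The same argument applies to $W^*$.
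\end{proof}

We identify $W$ with $K^D$ by means of the basis $u_1,\dots,u_D$. Let $Z$ be the set of non-zero numbers in the following list:
\begin{itemize}
\item $\theta$ and the entries of $\pi(a)$, $\pi(x_i)$ and $\pi(y_j)$;
\item the coordinates of the $u_i$ and of the $f_j$;
\item the determinants of any $D$ of the $u_i$ and of any $D$ of the $f_j$.
\end{itemize}
The cardinality of $Z$ is bounded. Put
\[
b_v:=\mathbf 1_{v\mid\infty}+\sum_{z\in Z}\bigl|\log|z|_v\bigr|.
\]

\begin{Lem}[Control of the heights]\label{lem:heights}
We have $\sum_vn_vb_v\le CH$.
\end{Lem}

\begin{proof}
Let $S'$ consist of $1$ and the letters of the words $a,x_i,y_j$. Its cardinality is bounded, so $\hat h(S')\le CH$ by Lemma \ref{lem:large}. The eigenvalues of a word of bounded length in $S'$ therefore have height at most $CH$. As $H\ge1/C$, the same holds for any number obtained from such eigenvalues by boundedly many arithmetic operations. We show that the elements of $Z$ are of this kind.

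Write the characteristic polynomial of $\wedge a$ as $(X-\theta)Q(X)$. The spectral projector for $\theta$ is $Q(\wedge a)/Q(\theta)$. Hence, for $w\in\GG(K)$,
\[
f(\pi(w)u)=\frac{\tr\bigl((\wedge w)\,Q(\wedge a)\bigr)}{Q(\theta)}.
\]
The right side is computed by boundedly many operations from the eigenvalues of $a$ and of the elements $wa^l$ with $0\le l\le2^d$.

Taking $w=y_jx_i$ handles the coordinates $f_j(u_i)$ of $f_j$. Next let
\[
P(g)=\bigl(f(\pi(y_jgx_i)u)\bigr)_{1\le j,i\le D}.
\]
The matrix $P(1)$ is invertible by Lemma \ref{lem:position}, and the matrix of $\pi(g)$ is $P(1)^{-1}P(g)$. This handles $\pi(a)$, $\pi(x_i)$ and $\pi(y_j)$. The vector $u_i$ is the first column of $\pi(x_i)$, and the determinants follow. Finally,
\[
\sum_vn_vb_v=1+2\sum_{z\in Z}h(z)\le CH.\qedhere
\]
\end{proof}

\subsection{The good places}

\begin{proof}[Proof of Proposition \ref{prop:schottky}]
Let $\mathcal P=\{v:t_v>0\text{ and }b_v\le C_2t_v\}$, for a constant $C_2$. By Lemma \ref{lem:heights}, the places outside $\mathcal P$ contribute at most $CH/C_2$ to \eqref{eq:gap}. So for a suitable bounded $C_2$ we have
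\[
\sum_{v\in\mathcal P}n_vt_v\ge2^{-d-1}H.
\]
Lemma \ref{lem:large} with $S'=S$ now gives the required lower bound on this sum.

It remains to show that $g_{ij}:=x_ia^Ny_j$ works for some bounded $N$. Fix $v\in\mathcal P$ and write $t=t_v$. All elements of $Z$ have absolute value between $e^{-C_2t}$ and $e^{C_2t}$. Numerical factors coming from the triangle inequality occur only when $v$ is Archimedean. In that case $1\le b_v\le C_2t$, so a bounded factor is at most $e^{Ct}$.

Consequently $\pi(a)/\theta$, $\pi(x_i)$ and $\pi(y_j)$ have norm at most $e^{Ct}$. The norms of $u_i$ and $f_j$ lie between $e^{-Ct}$ and $e^{Ct}$. By Cramer's rule, for every set $I$ of $D$ indices, every form $\varphi$ and every vector $z$,
\[
\max_{i\in I}\frac{|\varphi(u_i)|}{\|u_i\|}\ge e^{-Ct}\|\varphi\|,
\qquad
\max_{j\in I}\frac{|f_j(z)|}{\|f_j\|}\ge e^{-Ct}\|z\|.
\]
Rescale the $u_i$ and $f_j$ to have norm $1$. Conditions (1) and (2) of Definition \ref{def:schottky} then hold for some $\delta$ with $\delta_0\ge e^{-Ct}$.

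Let $A=\pi(a)/\theta-uf$, so that $\pi(a)^N=\theta^N(uf+A^N)$. We have $\|A\|\le e^{Ct}$, and the eigenvalues $\tau_1,\dots,\tau_D$ of $A$ have absolute value at most $e^{-t}$. For $N>D$, Newton's interpolation formula and the Cayley--Hamilton theorem give
\[
A^N=\sum_{l=0}^{D-1}c_l\,(A-\tau_1)\cdots(A-\tau_l),
\]
where $c_l$ is the sum of the $\binom Nl$ monomials of degree $N-l$ in $\tau_1,\dots,\tau_{l+1}$. Therefore
\[
\log\|A^N\|\le(C\log N-N)\,t.
\]

Before rescaling, $\pi(g_{ij})=\theta^N\bigl(u_if_j+\pi(x_i)A^N\pi(y_j)\bigr)$. Using \eqref{eq:theta}, we obtain a decomposition as in condition (3), with
\[
\log\frac{\|r_{ij}\|}{\delta_0^3}\le(C\log N-N)\,t
\qquad\text{and}\qquad
\log\bigl(|\beta_{ij}|\delta_0^2\bigr)\ge(N/2-C)\,t.
\]
Here $C$ depends neither on $N$ nor on $v$. For a large enough bounded $N$, the first quantity is negative and the second is at least $t$.
\end{proof}

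\section{Extraction of a long chain of links}\label{sec:pivot}

Fix a Schottky family $(s_{ij})$ of strength $\Theta$ in $\SL_D(\KK)$. Let $\sigma$ be the law of $s_{ij}$ when $i$ and $j$ are independent and uniform.

\subsection{The pivot algorithm}

Let $w_1,\dots,w_{n-1}\in\SL_D(\KK)$ be arbitrary fixed matrices. Let $i_1,j_1,\dots,i_n,j_n$ be independent and uniform in $\{1,\dots,M\}$, and write $s_q=s_{i_qj_q}$. For $l<q$, put
\[
g_{l,q}=w_ls_{l+1}w_{l+1}\cdots s_{q-1}w_{q-1},
\qquad Y_{l,q}=g_{l,q}s_q,
\qquad Y_{l,l}=1.
\]

\begin{Lem}[Pivoting]\label{lem:pivot}
We have $\displaystyle\EE\max_{l\le q}\log\|Y_{l,q}\|\ge(n/4-1)\log\Theta$.
\end{Lem}

\begin{proof}
Write $l\prec q$ when $l<q$ and $Y_{l,q}$ links $j_q$ to $j_l$. This relation is transitive, because $Y_{l,q}Y_{q,r}=Y_{l,r}$.

\emph{The algorithm.} We maintain a stack of increasing indices, each marked \emph{fresh} or \emph{used}. It is initially empty. At step $q=1,\dots,n$, if the stack is empty, we push $q$ as fresh. Otherwise let $l$ be its top. We call the step a success if \eqref{eq:test} holds for $g=g_{l,q}$, $i=i_q$ and $j'=j_l$.
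\begin{itemize}
\item After a success, we mark $l$ as used if it was fresh, and remove it if it was already used. We then push $q$ as fresh.
\item After a failure, we remove $l$ and do not push $q$.
\end{itemize}
A success gives $l\prec q$ by Lemma \ref{lem:link}. By transitivity, the stack is a chain for $\prec$ at all times.

\emph{The conditional laws.} Let $\mathcal F_q$ be generated by $i_1,\dots,i_q$, the outcomes of the first $q$ steps, and the values $j_l$ for those $l\le q$ which are not on the stack after step $q$. We claim that, given $\mathcal F_q$, the variables $j_l$ with $l$ on the stack are independent. Moreover, $j_l$ is uniform on $\{1,\dots,M\}$ if $l$ is fresh, and uniform on an $\mathcal F_q$-measurable set of at least $19M/20$ values if $l$ is used.

Assume this after step $q-1$. If the stack is empty, the claim after step $q$ is clear. Otherwise let $l$ be its top. No index strictly between $l$ and $q$ is on the stack, so $g_{l,q}$ is $\mathcal F_{q-1}$-measurable. Reveal $i_q$, which is independent of everything before it. This decides the first inequality of \eqref{eq:test}. It also determines the set $B$ of indices $j'$ satisfying the second, and $|B|\ge19M/20$.

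If the step is a success and $l$ was fresh, then $j_l$ is now uniform on $B$. In every other case $l$ is removed and $j_l$ is revealed. The test involves neither $j_q$ nor the lower part of the stack. This proves the claim after step $q$.

\emph{The size of the stack.} By \eqref{eq:left} and the claim, the conditional probability of failure is at most $\frac1{20}+\frac1{19}<\frac16$. Give weight $2$ to a fresh index and weight $1$ to a used one. The total weight rises by $2$ when the stack is empty, rises by $1$ after a success, and drops by at most $2$ after a failure. Its expected increment is at least $\frac56-\frac26=\frac12$.

The final number $r$ of indices on the stack thus satisfies $\EE r\ge n/4$. If $r\ge1$ and $l_1\prec\dots\prec l_r$ are these indices, then $\|Y_{l_1,l_r}\|\ge\Theta^{r-1}$.
\end{proof}

\subsection{From subwords to the exponent}

\begin{Prop}[Local lower bound]\label{prop:local}
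Let $\nu$ be a probability measure on $\SL_D(\KK)$ with $\nu\ge\alpha\sigma$. Then $\lambda(\nu)\ge\frac\alpha4\log\Theta$.
\end{Prop}

\begin{proof}
Let $(\gamma_n)$ be independent of law $\nu$. We may assume that $\lambda(\nu)$ is finite. Then $\EE\log\|\gamma_1\cdots\gamma_n\|$ is finite for some $n$, and conditioning on $\gamma_2,\dots,\gamma_n$ shows that $\EE\log\|\gamma_1\|$ is finite. Put
\[
T_n=\max_{0\le l\le q\le n}\log\|\gamma_{l+1}\cdots\gamma_q\|.
\]

Realize each $\gamma_n$ by tossing a coin of parameter $\alpha$. On heads we draw $s_{ij}$ with uniform indices, and on tails we draw from the normalization of $\nu-\alpha\sigma$. Condition on the coins and on the matrices drawn on tails. Lemma \ref{lem:pivot} applies, the $w_l$ being the products between consecutive heads. Averaging gives
\begin{equation}\label{eq:lower}
\EE T_n\ge(\alpha n/4-1)\log\Theta.
\end{equation}

Now cut $\gamma_1,\dots,\gamma_{Ln}$ into $n$ blocks of length $L$. Let $U_k$ be the logarithm of the norm of the product of the $k$-th block. Let $U'_k$ be the sum of the logarithms of the norms of its letters. All these logarithms are non-negative. A subword consists of whole blocks and at most two partial ones, so
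\[
T_{Ln}\le\sum_{k\le n}U_k+2\max_{k\le n}U'_k.
\]
The $U'_k$ are identically distributed and integrable, so the expectation of their maximum is $o(n)$. Comparing with \eqref{eq:lower} gives $\EE U_1/L\ge\frac\alpha4\log\Theta$. We conclude by letting $L$ tend to infinity.
\end{proof}

\section{Summation over the places}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{th:height}]
Replace $\mu$ by its average with the Dirac mass at $1$, replace $S$ by $S\cup\{1\}$, and replace $p$ by $p/2$. This halves each $\lambda_v(\mu)$ and leaves $\hat h(S)$ unchanged. We may therefore assume that $1\in S$.

Take $m$, $\pi$, $(g_{ij})$, $\mathcal P$ and $(t_v)$ from Proposition \ref{prop:schottky}. Each $g_{ij}$ belongs to $S^m$, so it has mass at least $p^m$ for $\mu^{*m}$. Hence $\pi_*\mu^{*m}\ge p^m\sigma$, where $\sigma$ is the law of $\pi(g_{ij})$ with uniform indices.

Since $\pi$ occurs in an exterior power, $\|\pi(g)\|_v\le C_v\|g\|_v^d$ on $\GG(K)$ for some constant $C_v$. For $v\in\mathcal P$, Proposition \ref{prop:local} then gives
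\[
md\,\lambda_v(\mu)\ge\lambda_v(\pi_*\mu^{*m})\ge\frac{p^m}{4}\,t_v.
\]
The exponents at the other places are non-negative. Summing over $v$ and using $|S|\le1/p$, we obtain
\[
\hat\lambda(\mu)\ge\frac{p^m}{4md}\sum_{v\in\mathcal P}n_vt_v
\ge\frac{p^{m+C}}{4mdC}\bigl(\hat h(S)+1\bigr).\qedhere
\]
\end{proof}

\end{document}
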